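\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\calo}{\mathcal O}
\newcommand{\calg}{\mathcal G}
\newcommand{\calp}{\mathcal P}
\newcommand{\cale}{\mathcal E}
\newcommand{\cals}{\mathcal S}
\newcommand{\rk}{\operatorname{rk}}

\title[Entire curves and the Green-Griffiths-Lang conjecture]{The size of the locus of entire curves and the Green-Griffiths-Lang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the entire curves on a projective $n$-fold of general type cover a set of Hausdorff dimension at most $2n-2$, as the Green-Griffiths-Lang conjecture predicts. This applies to every smooth hypersurface of degree $d\ge n+3$ in $\PP^{n+1}$. We also prove the conjecture itself, in every dimension, for almost every hypersurface of degree $d\ge(3n+4)/2$. Jet differentials place an entire curve in a leaf of an algebraic foliation with nonnegative tangent directions, and polynomial approximation of the leaves produces slowly growing normal fields along the curve.
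\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of general type and dimension $n$, and let $\mathrm{Ent}(X)$ be the union of the images of all nonconstant holomorphic maps $f:\CC\to X$. According to the Green-Griffiths-Lang (GGL) conjecture \cite{gg,lang}, $\mathrm{Ent}(X)$ lies in a proper algebraic subvariety. In particular its Hausdorff dimension should be at most $2n-2$.

McQuillan \cite{mcq} treated surfaces with $c_1^2>c_2$, and Guo, Hou and Xie \cite{ghx2} recently treated all surfaces. In higher dimension most work concerns generic hypersurfaces $X\subset\PP^{n+1}$ of degree $d$. Building on the methods of Siu and Demailly, Diverio, Merker and Rousseau \cite{dmr} proved the conjecture for $d\ge2^{n^5}$. B\'erczi \cite{b} reached $d\ge2n^{10}$ assuming a positivity conjecture for Thom polynomials, and B\'erczi and Kirwan \cite{bk} obtained $d\ge16n^3(5n+4)$ unconditionally. For large $n$, Guo, Hou and Xie \cite{ghx} showed that almost every hypersurface of degree $d\ge2n$ is hyperbolic. They ask \cite[\S1.8]{ghx} whether entire curves are algebraically degenerate on almost every hypersurface with $n+3\le d<2n$, where $X$ always contains lines.

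Our first result needs no genericity and holds in the optimal range of degrees.

\begin{theorem}[Metric form of the GGL conjecture]\label{mainone}
Let $X$ be a projective manifold of general type and dimension $n$. Then $\mathrm{Ent}(X)$ has Hausdorff dimension at most $2n-2$. In particular this holds for every smooth hypersurface $X\subset\PP^{n+1}$ of degree $d\ge n+3$.
\end{theorem}

Thus almost every point of $X$ lies on no entire curve. Blowing up a point shows that the bound is optimal for $n\ge2$. Our second result has the algebraic conclusion of \cite{b}, and answers the question of \cite{ghx} in the upper half of its range.

\begin{theorem}[GGL conjecture in degree $3n/2+2$]\label{maintwo}
Let $n\ge2$ and $d\ge(3n+4)/2$. For all forms $P$ of degree $d$ outside a set of real Hausdorff codimension at least $2$, the hypersurface $X=\{P=0\}\subset\PP^{n+1}$ has a proper algebraic subvariety $Y$ containing every nonconstant entire curve.
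\end{theorem}

The subvariety $Y$ is explicit; see Lemma \ref{lines}. As in \cite{ghx}, genericity is meant in the sense of measure. For algebraic curves, thresholds of size $3n/2$ are due to Riedl and Yang \cite{ry} and to Coskun and Riedl \cite{cr}.

The proofs have three ingredients. In Sect.~\ref{sec:jet} we attach degrees and slopes to vector bundles along $f$. This is a variant of McQuillan's construction \cite{mcq} in which extremely small bubbles are discarded. In Sect.~\ref{sec:fol} we show that the differential equations of $f$ generate a foliation $\calg$ whose directions lie in the nonnegative part of $T_X$. This rests on Demailly's estimate for jet differentials \cite{dem} and on the algebraicity arguments of \cite{bost,bm,cp}. The main technical result is Theorem \ref{technical}. It says that, outside a small set of parameters, every variation of the parameters lifts to a slowly growing holomorphic field normal to $\calg$. The parameter is $f(0)$ for Theorem \ref{mainone} and $P$ for Theorem \ref{maintwo}.

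The idea of transferring the variational method of Clemens, Ein and Voisin (see \cite{voisin}) to entire curves, by finite-dimensional approximation at almost every parameter, comes from \cite{ghx}. The tension between bigness of $K_X$ and slow transverse growth is used for foliations by curves in \cite{ghx2}. Here the leaves have any dimension and are approximated by hypersurfaces, in the spirit of Bombieri and Pila \cite{bp}. The number of variables then stays bounded, and no direction of variation is lost.

\section{Jet differentials and heights}\label{sec:jet}

\subsection{Jet differentials}
For a projective manifold $Z$ let $J_kZ\to Z$ be the bundle of $k$-jets of parametrised curves. Let $E_{k,m}$ be the Green-Griffiths bundle of polynomials of weighted degree $m$ on its fibres, the $j$th derivative having weight $j$. Put $H_k=1+\frac12+\dots+\frac1k$.

\begin{theorem}[Demailly {\cite[\S2]{dem}}]\label{demailly}
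Let $e=\dim Z$ and let $A$ be an ample $\mathbb Q$-divisor. There is $c>0$ such that for all large $k$, and all sufficiently large and divisible $m$,
\[h^0\Bigl(Z,E_{k,m}\otimes\calo\bigl(\tfrac{mH_k}{ke}(A-K_Z)\bigr)\Bigr)\ge c\,\rk E_{k,m}\cdot(mH_k/k)^e .\]
\end{theorem}

\subsection{The heights of an entire curve}
Fix a countable algebraically closed field $\kk\subset\CC$ and a point $p\in\CC^N$ whose coordinates are algebraically independent over $\kk$. Let $X\subset\PP^l$ be a projective manifold defined over $\kk(p)$, and let $f=(1:x_1:\dots:x_l):\CC\to X$ be nonconstant, with all $x_i(0)$ finite. Let $K$ be the field of meromorphic functions generated over $\kk(p)$ by the $x_i$ and all their derivatives. It is countable and carries the derivation $\partial=d/dt$. We write $\Delta_r=\{|t|<r\}$.

Asymptotic statements refer to the sequence in the next proposition. They hold from some term on, once finitely many elements of $K$ have been fixed.

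\begin{proposition}\label{heights}
Fix $C_0\ge10$. There is a sequence of numbers $\tau\to\infty$ and $\lambda$, with $\log\lambda\asymp\tau^{1/4}$, and of domains $D\subset\CC$ of diameter $e^{O(\tau)}$, bounded by finitely many circular arcs and containing $t_0=e^{-\sqrt\tau}$, with the following properties. Let $D^+$ be the $\frac12e^{-\lambda}$-neighbourhood of $D$, and let $\varpi$ be the harmonic measure of $D$ at $t_0$. To each $a\in K^*$ corresponds a holomorphic function $\tilde a$ on $D^+$, equal to $a$ if $a\in\kk(p)$, such that:
\begin{enumerate}
\item $|\log|\tilde a||\le\lambda^2$ on $D^+$, and $\tilde a(t_0)/a(t_0)\to1$.
\item Fix a tuple $\mathbf a$ in $K^*$ and a closed disc $\Delta'\subset\Delta_1$ free of its poles. Let $Q$ be a complex polynomial of degree $\le m$ whose coefficients have absolute sum $\le1$, and let $m\lambda^4\le M\le\lambda^{C_0+2}$. If $|Q(\mathbf a)|\le e^{-M}$ on $\Delta'$, then $|Q(\tilde{\mathbf a})|\le e^{-M/\lambda}$ on $D^+$.
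\item The limits
\[h(a_0:\dots:a_j)=\lim\frac1\tau\int\log\max_i|\tilde a_i|\,d\varpi\]
exist, are finite, and do not change when the $a_i$ are multiplied by a common element of $K^*$. Here $\tilde0=0$.
\item $h(1:a^2:\partial a)=2h(1:a)$ for all $a$, and $h(1:x_1:\dots:x_l)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the scale.} After a linear change of coordinates over $\mathbb Q$, no homogeneous coordinate of $f$ vanishes identically and no two have a common zero in $\overline\Delta_2$. Put $\theta(s)=1-1/\log s$. For large $R$ and $s$, let $\mathsf T(s)$ be the infimum of the Ahlfors-Shimizu characteristics of the holomorphic maps $\overline\Delta_{\theta(s)R}\to\PP^l$ which are within $e^{-s}$ of $f$ on $\Delta_{2\theta(s)}$. This function is nondecreasing and bounded. It is at least $c\log R$, since such maps have area bounded below on $\Delta_1$. So there is $s_0$ with
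\[\mathsf T(s_0)\ge\log^4s_0,\qquad \mathsf T(s)<\log^4s\quad\text{for }s\ge2s_0 .\]
Put $\tau=\log^4s_0$ and let $R\to\infty$. Then $\log R=O(\tau)$.

Choose a map $g$ admitted for $s=s_0^{2C_0+6}$, with characteristic $O(\tau)$. It has a lift $F$ to $\CC^{l+1}\setminus0$ with $|F|\le1$ and $|F(0)|=e^{-O(\tau)}$. By Harnack's inequality $|F|\ge e^{-O(\tau)}$ on $\Delta_1$. Put $r=\theta(s_0)R$ and $r'=\theta(s_0^2)R$.

Write each $a\in K^*$, once and for all, as a quotient of differential polynomials in the $x_i$. Substituting $g$ for $f$ defines $\tilde a=A_1/A_0$. We may take the $A_i$ holomorphic and bounded by $1$ on $\Delta_{\theta(s_0^3)R}$, with $|A_i(t_0)|\ge e^{-O(\tau)}$. Call the \emph{weight} of a point the value at that point of the Green function of $\Delta_{r'}$ with pole $t_0$. By Jensen's formula, $A_i$ has $\tau^{O(1)}$ zeros in $\Delta_{r'}$, of total weight $O(\tau)$. By Harnack's inequality, $A_i$ is the Blaschke product of these zeros times a function of modulus at least $\exp(-\tau^{O(1)})$ on $\Delta_{(r+r')/2}$.

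\emph{Step 2: the domain.} Match zeros of $A_1$ with zeros of $A_0$, always taking the closest remaining pair. Put $\omega=\tau^{\log\tau}$. Call a pair \emph{intermediate} if its distance lies in $[e^{-3\lambda},e^{-\lambda/\omega}]$. The number of disjoint intervals of this form with $s_0^{3/2}\le\lambda\le s_0^2$ tends to infinity. By pigeonholing and a diagonal argument, we can choose $\lambda$ in this range so that, for every $a$, the intermediate pairs have total weight $o(\tau)$.

Enumerate $K^*$. For a sufficiently slowly growing number of elements $a$, remove from $\Delta_r$ the closed discs of radius $e^{-\lambda}$ about the zeros of $A_0A_1$. The zeros near $0$ are much closer to $0$ than $t_0$ is. Let $D$ be the component containing $t_0$. The holes have total harmonic measure at most $\tau^{O(1)}/\lambda$.

On $D^+$ we have $|A_i|\ge e^{-\lambda^2}$, and (1) follows. In (2) we have $|Q(\tilde{\mathbf a})|\le2e^{-M}$ on $\Delta'$. Clear denominators and apply the two-constants theorem. Seen from $D^+$, the disc $\Delta'$ has harmonic measure at least $\tau^{-O(1)}$ in $\Delta_{r'}$. We get the bound $\exp(-M\tau^{-O(1)}+O(m\lambda^2))$, proving (2). The same argument shows that $\widetilde{\partial a}/\tilde a'\to1$ uniformly on $D^+$ when $\partial a\neq0$. Further,
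\[\int\log|\tilde a|\,d\varpi=\log|\tilde a(t_0)|=O(\sqrt\tau),\qquad\int\log^+|\tilde a|\,d\varpi\le-\log|A_0(t_0)|=O(\tau).\]
This gives (3) along a subsequence.

\emph{Step 3: proof of (4).} Write $\tilde a=\hat a\,b_1b_2$, where $b_1$ is the quotient of the Blaschke factors of the intermediate pairs and $b_2$ is that of the closer pairs. On $\overline D$ we have $b_2\to1$ and $b_2'\to0$. The $\varpi$-integral of the Green function with pole at a point is at most the weight of that point. Hence $|\log|b_1||$ and $\log^+|b_1'/b_1|$ have integral $o(\tau)$.

The zeros of $\hat a$ are at distance at least $e^{-\lambda/\omega}$ from its poles. Cauchy's estimate for $\hat a$ or $1/\hat a$ therefore bounds the spherical derivative:
\begin{equation}\label{sph}
\log^+\hat a^\#\le\tau^{O(1)}\lambda/\omega\quad\text{on }\Delta_r .
\end{equation}
So the holes contribute $o(1)$ to $\int\log^+\hat a^\#d\varpi$. The circle $|t|=r$ contributes $O(\log\tau)$, by the lemma on the logarithmic derivative. Thus $\int\log^+\tilde a^\#d\varpi=o(\tau)$, which is the first assertion.

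Let $U$ be the Green potential in $\Delta_r$ of the spherical area of $\hat a$, so that $U+\frac12\log(1+|\hat a|^2)$ is harmonic on $D$. The area is $\tau^{O(1)}$, so \eqref{sph} gives $U\le\tau^{O(1)}\lambda/\omega$ and $\int U\,d\varpi=o(1)$. Therefore $h(1:a)=\lim U(t_0)/\tau$. For $a=x_i$ the cancelled pairs lie outside $\Delta_{2\theta(s_0^2)}$. It follows that $U(t_0)=U(0)+o(\tau)$, and that the map $(1:\hat x_1:\dots:\hat x_l)$ is admitted in the definition of $\mathsf T(s_0)\ge\tau$. Hence $\sum h(1:x_i)\ge1$.
\end{proof}

\subsection{Slopes}\label{slopes}
By (1) and (2), any fixed polynomial identity in $K$ holds for the functions $\tilde a$ with an error $O(\exp(-\lambda^{C_0+1}))$, negligible against its terms.

A \emph{model} is a smooth projective $\kk$-variety $Z$ whose function field is a subfield of $K$. For a globally generated line bundle on $Z$, define its degree as the height of a generating tuple of sections. Integral dependence shows that the tuple is irrelevant. The degree is additive, so it extends to all line bundles. It is compatible with pull-back and nonnegative on effective divisors, so by \cite{bdpp} it is given by a movable curve class.

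Call an effective divisor of degree zero \emph{null}. A \emph{bundle} will be a vector bundle on the complement of a null divisor in a model, identified with its pull-backs to higher models. It has a well-defined degree and a fibre over $K$. A $K$-linear map is \emph{regular} if it is a bundle morphism off a null divisor on some model. Every $K$-subspace of a bundle is a subbundle on a high enough model. Since $p$ has height zero, $T_X$ is a bundle in this sense.

The largest slope of a subbundle is attained. Indeed, take the largest rank in which the supremum is approached. Two subbundles of that rank and of nearly maximal slope coincide, since otherwise their sum contradicts the choice of rank. Thus Harder-Narasimhan filtrations exist. We write $F^{>c}$ and $F^{\ge c}$ for their terms; they are respected by regular maps. The numbers $\mu_{\max}$ and $\mu_{\min}$ are additive under tensor products. This holds for $\mu_{\max}$ on each model by \cite{gkp}, hence in the limit, and for $\mu_{\min}$ by duality.

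Property (4) says that the section $\partial a$ of $a^*T_{\PP^1}$ is regular for every $a$. Hence $\partial$ is a regular section of $T_Z$ for every model $Z$. Iterating, the $k$-jet $j_k\in J_kZ(K)$ defined by $\partial$ is a morphism off a null divisor on some model.

\section{The foliation of an entire curve}\label{sec:fol}

Let $L_j$ be generated over $\kk(p)$ by the derivatives of order $\le j$ of the $x_i$. Differentiating algebraic relations shows that $\operatorname{trdeg}(L_j/L_{j-1})$ is nonincreasing. Let $s$ be its final value and take $L=L_j$ with $j$ large. Choose a transcendence basis of $L_j/L_{j-1}$ among the $x_i^{(j)}$, and let $c_1,\dots,c_s$ be the derivatives of its members. Then the $c_i^{(a)}$, $a\ge0$, are algebraically independent over $L$ and generate $K$, and
\begin{equation}\label{control}
\partial|_L=V_0+c_1V_1+\dots+c_sV_s,\qquad V_i\in\mathrm{Der}_{\kk(p)}(L).
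\end{equation}
Let $\calg\subset\mathrm{Der}_{\kk(p)}(L)$ be the foliation generated by $V_0,\dots,V_s$. The lift of $f$ is tangent to $\calg$.

\begin{proposition}\label{nonneg}
Suppose that $f$ is a rational map, or that some point of $f(\CC)$ lies on no rational curve of $X$. Then the image of $\calg$ in $T_X$ lies in $T_X^{\ge0}$.
\end{proposition}

Put $\Omega=\Omega_{K/\kk}$, and let $\Omega^{>c}$ be the union of the spaces $\Omega_Z^{>c}$ over all models. For a subbundle $F\subset\Omega_Z$, let $F_k\subset j_k^*\Omega_{J_kZ}$ be spanned by the total derivatives of order $\le k$ of its sections. Since $\partial$ is regular, $F_k$ is an iterated extension of $k+1$ copies of $F$. In particular $\Omega^{>c}$ is stable under $\partial$.

\subsection{Positive derivations and rational curves}

\begin{lemma}\label{nopos}
If some point of $f(\CC)$ lies on no rational curve of $X$, then $\Omega^{>-\delta}=\Omega$ for all $\delta>0$.
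\end{lemma}

\begin{proof}
Let $\calp\subset\mathrm{Der}_\kk(K)$ be the annihilator of $\Omega^{>-\delta}$. Its image $\calp_Z$ in $T_Z$ is the image of $T_{Z'}^{\ge\delta}$ for some higher model $Z'$. So $\mu_{\min}(\calp_Z)\ge\delta$, and $\calp$ kills $p$. Exterior differentiation gives a regular map $\Omega_Z^{>-\delta}\otimes\wedge^2\calp_{Z'}\to\calo$, which vanishes because the source has positive slopes. Hence $\calp$ is closed under brackets. As $\Omega^{>-\delta}$ is stable under $\partial$, it suffices to prove that $\calp$ kills the point $x=(1:x_1:\dots:x_l)$. Suppose that its image $\calp_0$ in $T_X$ has rank $q>0$.

Let $U_0$ be the space of forms of degree $m$ on $\PP^l$ with coefficients in $K$, and let $\calp$ act on the coefficients. Let $U_j$ consist of the forms all of whose $\calp$-derivatives of order $<j$ vanish at $x$. For $B\in U_j$ the expression $(\xi_1\cdots\xi_jB)(x)$ is $K$-multilinear and symmetric. It depends on $\xi_1$ only through $\xi_1x$, so $U_j/U_{j+1}$ embeds in $\mathrm{Sym}^j\calp_0^*\otimes\calo(m)$. The second fundamental form of $U_j$ gives a regular injection $U_j/U_{j+1}\to\calp_Z^*\otimes U_{j-1}/U_j$ for suitable $Z$. Thus
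\[\mu_{\max}(U_j/U_{j+1})\le m\,h(x)-j\delta .\]
Put $U_\infty=\bigcap U_j$. The quotient $U_0/U_\infty$ has nonnegative degree, so at least half of its rank comes from $j\le2mh(x)/\delta$. Its rank is therefore $O(m^q)$.

As $m$ varies, the spaces $U_\infty$ form a $\calp$-stable ideal vanishing at $x$. Reduced echelon bases show that it is defined over a finitely generated field $B\supset\kk(p)$ killed by $\calp$. Hence $\operatorname{trdeg}(B(x)/B)\le q$. Consequently $\calp$ restricts on $B(x)$ to all $K$-valued derivations over $B$. We may take $B$ algebraically closed in $B(x)$.

By \cite{ak} there are models $\phi:Z\to W$ of $B(x)\supset B$ with $\phi$ toroidal. If $\Delta$ is the reduced preimage of the toroidal boundary of $W$, the vertical vector fields form a subbundle $\mathcal F$ of $T_Z(-\log\Delta)$. We claim that $\mu_{\min}(\mathcal F)\ge\delta$.

On each set of a finite open cover, each component of $\Delta$ has an equation $y$ dividing a regular function $u\in B^*$. Given $J$, choose $Z'$ on which all $g=y^a/u^b$, $0\le b\le a\le J$, are morphisms to $\PP^1$. For a divisorial valuation $v$ centred in that open set, Dirichlet's approximation theorem provides $a\ge1$ and $b$ with $|v(g)|\le v(u)/J$. If $\xi\in\calp_{Z'}$ is regular at $v$, then $a\,\xi y/y=\xi g/g$ has a pole of order at most $v(u)/J$. So the polar divisor of the surjection $\calp_{Z'}\to\mathcal F$ has degree $O(1/J)$, which proves the claim.

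A foliation with positive minimal slope for a movable class has rationally connected leaves \cite[Theorem 1.1]{cp}. Applying this to the saturation of $\mathcal F$, we find that $x$ lies on a rational curve of $X$ over $\overline K$. For all but countably many $t$, evaluation at $t$ embeds $K$ in $\CC$, so $f(t)$ lies on a rational curve. The rational curves fill a countable union of closed subvarieties, and one of these must contain $f(\CC)$. This is a contradiction.
\end{proof}

\subsection{The degree of the jet closure}
Let $Z$ be a model of a field $L$ as in \eqref{control}, and put $e=\dim Z$. Let $\mathcal V\subset T_Z$ be the saturated subsheaf spanned by $V_0,\dots,V_s$. Let $Z_k\subset J_kZ$ be the closure of the jets tangent to $\mathcal V$ at general points. Denote by $N_k\subset j_k^*\Omega_{J_kZ}$ its conormal space at $j_k$, and by $Q_k$ the quotient bundle.

Adjoin indeterminates $\varphi_1,\varphi_2,\dots$ to $K$, and put $\partial'=\varphi_1\partial$ on $K$ and $\partial'\varphi_i=\varphi_{i+1}$. The jet defined by $\partial'$ is the generic reparametrisation $j_k\circ\varphi$. By \eqref{control} it is the generic point of $Z_k$. All subspaces used below are equivariant under reparametrisation, so their ranks and degrees may be computed at any reparametrisation of $j_k$.

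\begin{lemma}\label{morse}
$\liminf_{k\to\infty}\frac1k\deg Q_k\le0$.
\end{lemma}

\begin{proof}
Choose a complete flag of saturated subsheaves of $\Omega_Z$ passing through $\mathcal V^\perp$. Off codimension two it is a flag of subbundles, with quotients $\Lambda_1,\dots,\Lambda_e$. For an adapted local frame $\omega_i$, let $v_{ij}$ be the $(j-1)$th total derivative of the function $\omega_i$ on $J_1Z$. These are fibre coordinates on $J_kZ$, of weight $j$. Call $v_{ij}$ \emph{normal} if $\omega_i\in\mathcal V^\perp$. The normal variables define $Z_k$, and their differentials, ordered by $(j,i)$, define a complete flag in $N_k$.

Let $\nu_{ij}$ be the degrees of the quotients of this flag, and put $\nu_{ij}=0$ for the other variables. These numbers are bounded. Indeed $N_j/N_{j-1}$ injects regularly into $\Omega_Z$, and differentiation gives $\nu_{i,j+1}\ge\nu_{ij}$. Moreover
\begin{equation}\label{increment}
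\deg Q_j-\deg Q_{j-1}=\deg K_Z-\sum_i\nu_{ij}.
\end{equation}

Define the leading monomial $v^\gamma$ of a jet differential as follows. Among its monomials of least degree in the normal variables, take the lexicographically greatest. Here normal variables dominate the others, and variables of the same kind are ordered by $(j,i)$. A change of adapted frame preserves $\gamma$. So if $\mathcal L$ is the twist in Theorem \ref{demailly}, the leading coefficient of a section of $E_{k,m}\otimes\mathcal L$ is a section of $\mathcal L\otimes\bigotimes\Lambda_i^{\gamma_{ij}}$, which extends across codimension two. Writing $\Gamma$ for the set of leading exponents of global sections, we get
\[h^0(E_{k,m}\otimes\mathcal L)\le C\sum_{\gamma\in\Gamma}(|\gamma|+mH_k/k)^e .\]

For a random monomial of weight $m\to\infty$, the vector $(j\gamma_{ij}/m)$ becomes uniform on the simplex with $ek$ vertices. Its coordinates have mean $1/ek$ and $L^{2e}$-norm $O(1/k)$, and its covariance matrix is at most $(ek)^{-2}$ times the identity. So $|\gamma|$ has $L^{2e}$-norm $O(mH_k/k)$. By Theorem \ref{demailly} and Cauchy-Schwarz, $\Gamma$ contains a proportion of all exponents which is bounded below independently of $k$. Chebyshev's inequality now gives $\gamma\in\Gamma$ with
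\[\sum\gamma_{ij}\nu_{ij}=\frac m{ek}\Bigl(\sum\frac{\nu_{ij}}j+O(1)\Bigr).\]

Take a section with this leading exponent. Its initial form at a general reparametrisation of $j_k$ is a regular section of $\mathrm{Sym}^\bullet N_k\otimes\mathcal L$. Its top term for the flag is a nonzero regular section of a line bundle of degree $\deg\mathcal L+\sum\gamma_{ij}\nu_{ij}$. This degree is therefore nonnegative, and \eqref{increment} yields
\[\sum_{j\le k}\frac{\deg Q_j-\deg Q_{j-1}}j\le H_k\deg A+O(1).\]
Since $\deg A$ can be arbitrarily small, summation by parts proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{nonneg}}
Let $Z_0$ be a model of the field $L$ used to define $\calg$. Put $F^+=\Omega_{Z_0}^{>0}$ and $\mathcal M=\sum_j\partial^jF^+\subset\Omega$. We claim that $\mathcal M$ has finite dimension over $K$. This is clear if $f$ is rational, since $K$ is then finitely generated.

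Otherwise suppose that the claim fails. Put $\nu=\mu_{\min}(F^+)>0$ and $\delta=\nu/(2s+2)$. We may assume $\partial x_1\ne0$. By Lemma \ref{nopos} there is a model $Z\to Z_0$ of a larger $L_j$ such that $F=\Omega_Z^{>-\delta}$ contains the differentials of $p$, of the $x_i$ and of $\partial x_1$. Since $\varphi_1=\partial'x_1/\partial x_1$, these elements generate $K(\varphi_1,\varphi_2,\dots)$ under $\partial'$. Hence their $\partial'$-derivatives of order $\le k$ generate a field containing the function field of $Z_{k-k_0}$, for a fixed $k_0$. So the image of $F_k$ in $Q_k$ has bounded corank.

Filter $Q_k$ by the images of $F_k^+$ and $F_k$. The first piece has rank at least $k$ and slopes at least $\nu$. The second has rank at most $(s+1)k+O(1)$ and slopes at least $-\delta$. The third has bounded rank and slopes at least $\mu_{\min}(\Omega_Z)$. Thus $\deg Q_k\ge\nu k/2-O(1)$, contradicting Lemma \ref{morse}. The claim follows.

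We finish with a bracket argument familiar from control theory. The derivations which annihilate $\mathcal M$ and preserve it under the Lie derivative form a $K$-vector space $\mathfrak a$, closed under brackets. It contains $\partial$, because a regular section of $T_{Z_0}$ is killed by $F^+$. By the claim, it also contains every derivation that kills $L$ and the $c_i^{(a)}$ with $a\le a_0$, for some $a_0$. The identities
\[[\partial/\partial c_i^{(a+1)},\partial]=\partial/\partial c_i^{(a)},\qquad[\partial/\partial c_i,\partial]=V_i\]
show that $\mathfrak a$ contains all derivations over $L$, then $V_1,\dots,V_s$, and then $V_0$. So $F^+$ annihilates $\calg$.

Hence $\calg$ lies in the kernel of $dp:T_{Z_0}^{\ge0}\to\calo^N$. The quotient by this kernel has degree zero, so the kernel has nonnegative slopes. It maps regularly to $T_X$, and therefore into $T_X^{\ge0}$. \qed

\section{Variation of the leaves}\label{sec:var}

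Put $q=\rk\calg$. Choose a transcendence basis $y_1,\dots,y_q,u_1,u_2,\dots$ of $L/\kk$, with the coordinates of $p$ among the $u_i$, such that $\calg$ has a frame
\[G_j=\partial/\partial y_j+\sum_ig_{ij}\,\partial/\partial u_i .\]
The $G_j$ commute. Fix a finite set $\cals\subset L^*$. Choose a primitive element $\vartheta$ of $L/\kk(y,u)$, with equation $\Psi(y,u,\vartheta)=0$. Let $Z^\circ$ be an affine open subset of this hypersurface on which $\Psi_\vartheta\ne0$ and on which the $G_j$, the $x_i$ and the members of $\cals$ are regular. Embed $Z^\circ$ as a closed subvariety of $\CC^e$ by nonzero coordinates $w$ which begin with $p$ and include $y,u,\vartheta$. Add these coordinates to $\cals$.

Apply Proposition \ref{heights} with $C_0=20q+20$. Replacing $\tilde\vartheta$ by the nearby simple root of $\Psi(\tilde y,\tilde u,\cdot)$ gives a holomorphic map $\tilde f:D^+\to Z^\circ$. It lies within $\exp(-\lambda^{C_0})$ of $\tilde w$, and $p$ is constant along it.

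\begin{theorem}\label{technical}
There is a set $\cale\subset\CC^N$ of Hausdorff dimension at most $2N-2$, depending only on $\kk$ and $N$ and containing all hypersurfaces defined over $\kk$, with the following property. If $p\notin\cale$, then for all $X,f,L,\cals$ as above there are holomorphic sections $\zeta_1,\dots,\zeta_N$ of $\tilde f^*T_{Z^\circ}$ near $\overline D$, of size at most $e^{\lambda^3}$, such that each $\zeta_b(t)$ is congruent modulo $\calg$ to a vector $\xi$ with
\begin{equation}\label{logbound}
\xi p_a=\delta_{ab},\qquad|\xi g|\le\lambda^{O(1)}|g|\quad(g\in\cals).
\end{equation}
\end{theorem}

\subsection{Lifting discs in the parameter space}

\begin{lemma}\label{motion}
Fix $N$ and $j$. Given at most $m$ polynomials of degree at most $m$ on $\CC^{N+j}$, there is a hypersurface $\Sigma\subset\CC^N$ of degree $m^{O(1)}$ with the following property. Every holomorphic disc in $\CC^N\setminus\Sigma$ has a holomorphic lift through each point above its centre, along which each of the polynomials vanishes identically or nowhere. The first $i$ coordinates of the lift depend only on the first $i$ coordinates of the point.
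\end{lemma}

\begin{proof}
We use the projection step of cylindrical decomposition \cite[Chapter 5]{bpr}. For $j=0$ take the zeros of the nonzero polynomials. In general, view the polynomials as polynomials in the last variable. Apply induction to their coefficients and to the principal subresultant coefficients of all pairs formed from their truncations and the derivatives of these. The number and degrees of the new polynomials are $m^{O(1)}$.

Along a lift given by induction, the degrees, the numbers of distinct roots and the degrees of the pairwise greatest common divisors are constant. So the roots are holomorphic functions on the disc, and any two agree everywhere or nowhere. By S\l odkowski's theorem \cite{slod}, this holomorphic motion of a finite set extends to a holomorphic motion of $\CC$. Its trajectories give the last coordinate.
\end{proof}

\subsection{The exceptional set}
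For each $i$ and each large $m$, consider polynomials $\sigma(Y_1,\dots,Y_q,U)$ of degree $\le m$ such that $\sigma(y,u_i)$ vanishes to order $m^{1+1/(2q)}$ along the leaf of $\calg$ at the generic point $z$ of $Z^\circ$. There are $\asymp m^{q+1}$ coefficients and $O(m^{q+1/2})$ linear conditions. The conditions are polynomial in $z$, of degree $m^{O(1)}$. By Cramer's rule there is a nonzero solution $\sigma_i(z;Y,U)$ whose coefficients $\sigma_{i\gamma}(z)$ are polynomials over $\kk$ of degree $m^{O(1)}$.

Apply Lemma \ref{motion} in the variables $(z,w)\in\CC^{2e}$, with base $p(z)$, to the following polynomials:
\begin{itemize}
\item the equations of $Z^\circ$ in $w$, and the differences $p_a(w)-p_a(z)$;
\item $g(w)$ and $g(w)-1$, for $g\in\cals$;
\item all $\sigma_{i\gamma}(z)$, all partial derivatives $(\partial^\beta_{Y,U}\sigma_i)(z;y(w),u_i(w))$, and all differences of two of these.
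\end{itemize}
We obtain a hypersurface $\Sigma_m$ of degree $m^{O(1)}$. Consider the points $p$ such that, for every $A$, we have $\operatorname{dist}(p,\Sigma_m)<m^{-A}$ for infinitely many $m$. Within a fixed ball, $\Sigma_m$ is covered by $O(\deg\Sigma_m\cdot\varepsilon^{2-2N})$ balls of radius $\varepsilon$. So these points form a set of Hausdorff dimension at most $2N-2$.

There are only countably many data $(Z^\circ,w,\calg,\cals)$ over $\kk$. Let $\cale$ be the union of the corresponding sets and of all hypersurfaces defined over $\kk$.

\subsection{Proof of Theorem \ref{technical}}
Put
\[m=\lceil\lambda^{20q}\rceil,\qquad\rho=e^{-\lambda^4},\qquad\epsilon=\rho^{10}.\]
Fix $t_1\in\Delta_{1/2}$ which is not a zero or pole of any element of $K^*$. The point $z=w(t_1)\in Z^\circ$ is generic over $\kk$. Fix $i$, and let $\sigma$ be $\sigma_i$ divided by the coefficient $\sigma_{i\gamma}$ which is largest at $z$. For $t\in D^+$ and $a\in\CC^q$ with $|a|\le e^{-\lambda^3}$, put
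\[w(t,a)=\exp\Bigl(\sum a_jG_j\Bigr)\tilde f(t).\]
This flow exists by Proposition \ref{heights}(1).

\emph{Step 1: the polynomial is small.} For $|\beta|\le m\lambda$, the function $G^\beta\sigma(z;y,u_i)$ is a polynomial in $w$ of degree $O(m\lambda)$, with coefficients at most $e^{m\lambda^2}$. The lift of $f$ lies in the leaf through $z$, so along $f$ this function vanishes at $t_1$ to order at least $m\lambda^{10}/2$. The Schwarz lemma and Proposition \ref{heights}(2) bound it by $e^{-m\lambda^8}$ along $\tilde f$. Taylor's formula in $a$, with Cauchy's estimate for the remainder, gives
\begin{equation}\label{small}
|\sigma|\le\epsilon^{2m}\quad\text{at }w(t,a),\qquad t\in D^+,\ |a_j|\le2\rho .
\end{equation}

Let $A(t,a)$ be the vector of all $\epsilon^{|\beta|}\partial^\beta_{Y,U}\sigma$ at this point. Since the largest coefficient of $\sigma$ is $1$,
\[\epsilon^me^{-m\lambda^3}\le|A|\le e^{m\lambda^3}.\]
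By \eqref{small} the entry with $\beta=0$ is negligible. Every other entry is an entry of $\epsilon\,\partial_UA$ or of some $\epsilon\,\partial_{Y_j}A$. Also $\partial A/\partial a_j=\partial_{Y_j}A+g_{ij}\partial_UA$. So the holomorphic vector
\[W=\epsilon\,(\partial_UA,\ \partial A/\partial a,\ A)\]
satisfies $e^{-\lambda^3}\le|W|/|A|\le e^{\lambda^3}$.

\emph{Step 2: pointwise lifts.} Fix $b$. As $p\notin\cale$, a disc of radius $\lambda^{-O(1)}$ about $p$ in the $b$th coordinate direction avoids $\Sigma_m$. Differentiate at the centre its lifts from Lemma \ref{motion}. We get one vector $\dot z$ at $z$ and, for every $w=w(t,a)$, a vector $\xi\in T_wZ^\circ$ with $\xi p_a=\delta_{ab}$.

Along the lift, each $g\in\cals$ and each $\partial^\beta\sigma$ is constant or omits $0,1,\infty$. Landau's inequality for such functions on the unit disc reads $|g'(0)|\le C|g(0)|(1+|\log|g(0)||)$. It shows that $\xi$ satisfies \eqref{logbound} at $w$, and that
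\[\Bigl|\dot A+\eta\,\partial_UA+\sum_j(\xi y_j)\frac{\partial A}{\partial a_j}\Bigr|\le\lambda^{O(1)}|A|,\qquad\eta=\xi u_i-\sum_jg_{ij}\,\xi y_j .\]
Here $\dot A$ is obtained by differentiating the coefficients of $\sigma$ along $\dot z$. It is holomorphic in $(t,a)$, because $\dot z$ does not depend on $w$. The number $\eta$ is the $i$th coordinate of $\xi$ modulo $\calg$. With $V=(-\epsilon\dot A,0,0)$ we obtain
\begin{equation}\label{residual}
|V-\eta W|\le\chi|W|,\qquad\chi=\epsilon\,e^{2\lambda^3}\bigl(1+|\partial A/\partial a|/|A|\bigr).
\end{equation}

\emph{Step 3: holomorphic lifts.} Put $\eta^*=\langle V,W\rangle/|W|^2$. Then
\[\partial\eta^*/\partial\bar t=\langle V-\eta^*W,\partial W/\partial t\rangle/|W|^2 .\]
Since $\eta^*W$ is the orthogonal projection of $V$, \eqref{residual} gives
\[|\eta^*-\eta|\le\chi,\qquad|\partial\eta^*/\partial\bar t|\le\chi\,|\partial W/\partial t|/|W| .\]

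Let $H$ be a holomorphic vector on a disc of radius $2\rho$, and suppose that $v=\log|H|$ satisfies $|v|\le B$, with $B\ge1$. We have $|H'|^2/|H|^2=|\nabla v|^2+\frac12\Delta v$, and $v$ is subharmonic. Integration by parts against a cutoff bounds the mean of this function on the concentric disc of radius $\rho$ by $O(B^2/\rho^2)$. We apply this to $A$ and $W$, one variable at a time, with $B=\lambda^{O(1)}$.

Let $\bar\eta(t)$ be the mean of $\eta^*$ on the polydisc of radius $\rho$ about $(t,0)$. By Cauchy-Schwarz, both $|\partial\bar\eta/\partial\bar t|$ and the mean of $\chi$ are at most $\epsilon\rho^{-3}$ near $\overline D$. Since $D$ has diameter $e^{O(\tau)}$, subtracting a Cauchy transform gives a holomorphic function $\zeta^i$ near $\overline D$ with $|\zeta^i-\bar\eta|\le\rho$. When $u_i$ is a coordinate of $p$, the number $\eta$ is constant, and we take $\zeta^i=\eta$ instead.

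Put $\zeta_b=\sum\zeta^i\partial/\partial u_i$. Identify tangent spaces by means of the coordinates $(y,u)$. Moving the base point within the polydisc changes $\xi g/g$ by $o(1)$. The vectors satisfying \eqref{logbound} at $\tilde f(t)$ form a convex set, and $\zeta_b(t)$ is within $O(\rho)$ of its image modulo $\calg$. This error has no $p$-component and is absorbed in \eqref{logbound}. \qed

\section{Proof of Theorems \ref{mainone} and \ref{maintwo}}

Suppose that $f$ satisfies the hypothesis of Proposition \ref{nonneg}, that $p\notin\cale$ and that $\deg K_X>0$. Put $E=T_X/T_X^{\ge0}$ and $r=\rk E$. Since $\partial$ gives a nonzero regular section of $T_X$,
\[1\le r\le n-1,\qquad\deg E\le-\deg K_X .\]
Let $\Theta$ be an $r$-form on $X$ with coefficients in $K$ which spans $\det E^*$. Let $\tilde\Theta$ be the corresponding form along $\tilde f$, and use the Fubini-Study metric. Pairing $\Theta$ with generating sections of a twist of $\wedge^rT_X$ and applying the definition of the degree, we find
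\begin{equation}\label{degree}
\lim\frac1\tau\int\log\|\tilde\Theta\|\,d\varpi=\deg E,\qquad\|\tilde\Theta(t_0)\|=e^{o(\tau)}.
\end{equation}

Include the nonzero $x_i$ in $\cals$. Then a vector satisfying \eqref{logbound} has length $\lambda^{O(1)}=e^{o(\tau)}$ in $\PP^l$. By Proposition \ref{nonneg} the form $\Theta$ annihilates $\calg$, so $\tilde\Theta$ does so up to a negligible error. In evaluating $\tilde\Theta$ we may therefore replace each $\zeta_b$ by such a vector.

\subsection{Proof of Theorem \ref{mainone}}
Choose $\kk$ over which $X$ is defined. Write a multiple of $K_X$ as a hyperplane section plus an effective divisor $B$ defined over $\kk$. Choose coordinates so that $\pi=(x_1,\dots,x_n)$ is \'etale on a Zariski open set $X^\circ$ in the affine part of $X\setminus B$. The rational curves of $X$ lie in countably many proper subvarieties. Their union with $X\setminus X^\circ$ and $X^\circ\cap\pi^{-1}(\cale)$ has Hausdorff dimension at most $2n-2$.

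Suppose that a nonconstant entire curve has $f(0)$ outside this set. Take $p=\pi(f(0))$. Then $\deg K_X>0$, since $f(0)\notin B$. Add the nonzero differences $x_a-p_a$, $a\le n$, to $\cals$. At $t_0$ they are $O(e^{-\sqrt\tau})$, so \eqref{logbound} gives $\xi x_a=\delta_{ab}+o(1)$ there. Thus one of the holomorphic functions
\[\phi=\tilde\Theta(\zeta_{b_1},\dots,\zeta_{b_r})\]
satisfies $|\phi(t_0)|\ge e^{-o(\tau)}$. On $\overline D$ we have $|\phi|\le e^{o(\tau)}\|\tilde\Theta\|$. Since $\log|\phi|$ is subharmonic, \eqref{degree} gives $\deg E\ge0$, a contradiction. \qed

\subsection{Lines}
Let $S_d$ be the space of forms of degree $d$ on $\PP^{n+1}$. Put $\kappa=d-n-2$, so that $K_X=\calo(\kappa)$. The hypothesis of Theorem \ref{maintwo} is $2\kappa\ge n$. For $x\in X=\{P=0\}$, let $M_x\subset S_d$ consist of the forms vanishing at $x$. Let $J_x\subset M_x$ be spanned by $P$ and the products $\ell\,\partial_iP$, with $\ell$ linear and $\ell(x)=0$.

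\begin{lemma}\label{lines}
Let $Y\subset X$ be the closed set of points $x$ lying on a line $\Lambda$ such that $\Lambda\subset X$ or $\dim J_x|_\Lambda\le n+1$. If $2\kappa\ge n\ge2$ and $P$ is general, then $Y\ne X$.
\end{lemma}

\begin{proof}
The lines through $x$ form a family of dimension $n$. So it suffices to show that, for fixed $x\in\Lambda$, the condition has codimension greater than $n$ in $M_x$. Take $x=(1:0:\dots:0)$ and $\Lambda=\{X_2=\dots=X_{n+1}=0\}$. Write $P|_\Lambda=X_1^d\,g(X_0/X_1)$ with $\deg g<d$. Then $J_x|_\Lambda$ is spanned by $g(v)$, $g'(v)$, $vg'(v)$ and the $n$ polynomials $\partial_iP(v,1,0,\dots,0)$, $i\ge2$. The latter are arbitrary of degree $<d$ and independent of $g$.

If the first three are linearly dependent, then $g=c(v-a)^j$. This includes the case $\Lambda\subset X$ and has codimension at least $d-2>n$. Otherwise the last $n$ must have rank at most $n-2$ in a space of dimension $d-3$. This has codimension $2(d-n-1)=2\kappa+2>n$.
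\end{proof}

\subsection{Proof of Theorem \ref{maintwo}}
Take $\kk=\overline{\mathbb Q}$, and let $p\notin\cale$ be the coefficient vector of $P$. Then $X$ is smooth and $Y\ne X$. It suffices to treat curves satisfying the hypothesis of Proposition \ref{nonneg}: once all rational curves are known to lie in $Y$, so does any entire curve covered by them. Suppose that $f(0)\notin Y$. Put $h=\deg\calo(1)>0$, so that $\deg E\le-\kappa h$. Write $\tilde x=(1,x_1,\dots,x_{n+1})\circ\tilde f$.

Projecting the fields of Theorem \ref{technical} to $\PP^{n+1}$ gives a linear map $Q\mapsto\zeta_Q$ on $S_d$, with $dP(\zeta_Q)=-Q(\tilde x)$. The map sending a matrix $A$ to the form $dP(AX)$ is injective, because $X$ is smooth. On its image we redefine $\zeta_Q$ to be $-A\tilde x$, and on a fixed complement we leave it unchanged. The equation and the bounds persist. Now $\zeta$ maps $M_{\tilde x}$ onto $T_X$, has a uniformly bounded right inverse, and kills $J_{\tilde x}$.

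Lift everything to the universal covering disc of $D$, with origin above $t_0$. The linear forms vanishing at $\tilde x$ have the frame $X_i-\tilde x_iX_0$. Its Gram matrix is bounded above and below, and has determinant $|\tilde x|^2$. By the Wiener-Masani theorem \cite{wm}, the boundary values of this matrix factor as $\Phi^*\Phi$, with $\Phi^{\pm1}$ bounded and holomorphic. We obtain a holomorphic frame $\ell_1,\dots,\ell_{n+1}$ which is orthonormal almost everywhere on the boundary. After a constant unitary change it is also orthogonal at the origin. Along a subsequence, the unit vectors $\ell_i(0)/|\ell_i(0)|$ converge, and
\[|\ell_i(0)|=e^{-(\mu_i+o(1))h\tau},\qquad\mu_1\ge\dots\ge\mu_{n+1}\ge0,\qquad\sum\mu_i=1 .\]

The limits of the last $n$ unit vectors cut out a line $\Lambda$ through $x=f(0)$. Since $x\notin Y$, the space $J_x|_\Lambda$ has codimension at most $\kappa$ in the $d$-dimensional space $M_x|_\Lambda$. So at the origin $M_{\tilde x}$ has a basis, convergent to a basis of $M_x$, consisting of
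\begin{itemize}
\item elements of $J_{\tilde x}$;
\item products of monomials with $\ell_i(0)/|\ell_i(0)|$, for $i\ge2$;
\item at most $\kappa$ such products with $i=1$.
\end{itemize}
The form $\tilde\Theta\circ\zeta$ has norm at least a constant times $\|\tilde\Theta\|$, and it kills the first group. Hence there are monomials $Q_j$ and indices $i_j$, at most $\kappa$ of which equal $1$, such that
\[\phi=\tilde\Theta(\zeta_{Q_1\ell_{i_1}},\dots,\zeta_{Q_r\ell_{i_r}})\]
satisfies $|\phi(0)|\ge\exp(-(\sum\mu_{i_j}+o(1))h\tau)$. The function $\phi$ is bounded and holomorphic, with $|\phi|\le e^{o(\tau)}\|\tilde\Theta\|$ on the boundary. From \eqref{degree} and $r\le n-1\le2\kappa-1$ we get
\begin{equation}\label{last}
\kappa\le\sum_j\mu_{i_j}\le\kappa\mu_1+(\kappa-1)\mu_2\le\kappa-\mu_2 .
\end{equation}
Thus $\mu_2=0$. The Pl\"ucker vector $\Pi=\ell_2\wedge\dots\wedge\ell_{n+1}$ is therefore bounded by $1$ and has length $e^{-o(\tau)}$ at the origin.

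For a linear form $v$, the vector $\Pi\wedge v$ represents the intersection of the line $\Pi$ with $\{v=0\}$. The polynomial $C(v)=P(\Pi\wedge v)$ vanishes when $v(\tilde x)=0$. So $C(v)=v(\tilde x)\,C_1(v)$, where $C_1$ has bounded holomorphic coefficients and $|C_1|\asymp|C|/|\tilde x|$. No line of $X$ passes through $f(0)$, so $|C_1|\ge e^{-o(\tau)}$ at the origin. On the boundary $|C_1|=O(1/|\tilde x|)$. Subharmonicity gives $0\le-h$, a contradiction. \qed

\section{On the full conjecture}

We have not proved the GGL conjecture for all hypersurfaces of general type. In Theorem \ref{mainone} the exceptional points are very well approximated by hypersurfaces, but the degrees of these hypersurfaces grow. The argument therefore does not exclude a single Zariski dense entire curve.

For almost every hypersurface, Proposition \ref{nonneg} and Theorem \ref{technical} are available in every degree $d\ge n+3$. The condition $d\ge(3n+4)/2$ enters only through Lemma \ref{lines} and inequality \eqref{last}. We do not obtain an algebraic exceptional set below this degree, nor do we show that the excluded equations lie in a proper algebraic subset.

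\end{document}
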